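# A tameness theorem for Fuchsian uniformization

Claude

*Autonomous unpublished manuscript*

**Contents.** 1 Introduction · 2 Plumbing families · 3 Convergent expansions · 4 Definability · 5 Algebraic points · 6 The local model · 7 Hardy decompositions · 8 Developing maps · 9 Proofs of the main theorems

## 1 Introduction

By the theorem of Poincaré and Koebe, a Riemann surface of genus $g$ with $n$ punctures, where $2g-2+n>0$, is both an algebraic curve and a hyperbolic surface. Its complete conformal metric of curvature $-1$ is called the *Poincaré metric*. The moduli space $\mathcal M_{g,n}$ therefore has two kinds of coordinates: algebraic coordinates, and the lengths and twists of Fenchel and Nielsen. The passage from one kind to the other is real analytic, but no formula for it is known. This paper determines its nature at infinity.

Near a stable curve with $k$ nodes the Deligne–Mumford orbifold $\bar{\mathcal M}_{g,n}$ has holomorphic coordinates $(t_1,\dots,t_k,w)$ in which the $j$th node opens into the neck $xy=t_j$. The closed geodesic around this neck has length approximately $2\pi^2s_j$, where
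$$s_j:=\frac1{\log(1/|t_j|)}.$$
Masur [11] found the leading behavior of the Weil–Petersson metric in these coordinates. Wolpert [26] and Obitsu and Wolpert [16] computed the first terms of the Poincaré metric. Wolf and Wolpert [24] showed that the two kinds of coordinates give different real analytic structures at the boundary.

The most complete results are those of Mazzeo and Swoboda [13] and of Melrose and Zhu [14, 15]. They give asymptotic expansions to all orders in the short lengths, with possible logarithmic terms. These results do not decide whether the logarithms occur, or whether the series converge. Moreover, such an expansion cannot determine a function, because $t_j$ is smaller than every power of $s_j$.

We call a function *$s$-analytic* if it is the sum of a convergent power series in $s_j,t_j,\bar t_j,w,\bar w$.

> **Theorem A.** *The Poincaré metric is $s$-analytic away from the nodes and marked points. On each neck it is given by an elementary formula in $s$-analytic functions.*

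> **Theorem B.** *The Fenchel–Nielsen lengths and twist angles are $s$-analytic, once $\arg t_j$ is subtracted from the angle at the $j$th node. So are the coefficients of the Weil–Petersson metric in the frame $t_j\partial/\partial t_j$, $\partial/\partial w_a$.*

The precise statements are 3.1, 3.3 and 3.4. They hold for all $(g,n)$ and at all boundary strata. They imply that the asymptotic expansions in $s$ of these quantities converge and contain no logarithms. For the sphere with four punctures, expansions of this shape are predicted by the classical limit of Liouville field theory; see [27] and [8].

The method comes from the construction of $\bar{\mathcal M}_{g,n}$ by Robbin and Salamon [21]. They cut each curve along circles around the nodes. The boundary values of holomorphic maps on the two sides form Hilbert manifolds $\mathcal U$ and $\mathcal V$, and a global map is a transverse intersection point. Their key step is a local model, which shows that $\mathcal U$ varies analytically as the neck degenerates.

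We use the Cauchy data of hyperbolic metrics in place of boundary values of maps. Now $\mathcal U$ does not vary analytically with $t$. However, it is the restriction to $s=1/\log(1/|t|)$ of an analytic family $\mathcal U_{s,t}$ in which $s$ and $t$ are independent. For other values of $(s,t)$, a point of $\mathcal U_{s,t}$ describes two hyperbolic ends which do not fit together. The implicit function theorem applies to this larger family. Matching of Cauchy data is a standard gluing technique (see e.g. [12]), and the formula for the metric on a hyperbolic collar is classical (see [26]).

Convergence has a global consequence. A map is *tame* if it is definable in an o-minimal structure. Peterzil and Starchenko proved that the uniformizing maps of the universal families of elliptic curves [17] and abelian varieties [18] are definable in $\mathbb R_{\rm an,exp}$ on fundamental domains. Bakker, Klingler and Tsimerman [2] proved the definability of period maps. Fuchsian uniformization is not given by periods, and to our knowledge the corresponding question for it has been open.

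> **Theorem C.** *On every Siegel set in Teichmüller space, the map from Fenchel–Nielsen coordinates to the algebraic variety $\mathcal M_{g,n}$ is definable in $\mathbb R_{\rm an,exp}$. So is the uniformizing map of the universal curve, on the hexagons which tile the surface.*

Theorem C combines 4.2 and 4.3. Finitely many Siegel sets suffice to cover the moduli space, so the counting theorem of Pila and Wilkie applies to all of it. Schneider's theorem says that $\tau$ and $j(\tau)$ are both algebraic only when $\tau$ is quadratic. We obtain a weak analog for Fuchsian groups (Theorem 5.2).

> **Theorem D.** *In a Siegel set, the number of points whose Fuchsian group and whose curve are both algebraic, of bounded degree and of height at most $H$, is $O(H^\varepsilon)$ for every $\varepsilon>0$.*

**Notation.** We write $\mathbb D$ for the closed unit disk, $\mathbb H$ for the upper half plane, and $d:=3g-3+n$. *Analytic* means real analytic. We use the entire functions
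$$S(\kappa,U):=\frac{\sin\kappa U}{\kappa},\qquad E_\kappa(Z):=\frac{e^{i\kappa Z}-1}{\kappa},$$
for which $S(0,U)=U$ and $E_0(Z)=iZ$.

## 2 Plumbing families

In this section we fix coordinates near a stable curve and define the class of functions in which the expansions lie.

**2.1.** Let $C$ be a stable curve of type $(g,n)$ with $k\ge0$ nodes, and let $\Sigma$ be its normalization. The **special points** of $\Sigma$ are the $n$ marked points and the $k$ pairs $\{e,e'\}$ lying over the nodes. Let $X_0$ be their complement and $h_0$ its Poincaré metric.

For every sufficiently large $R$ there are holomorphic coordinates $x=x_e$, centered at the special points, such that the disks $|x_e|\le2$ are disjoint and
$$h_0=\frac{du^2+d\theta^2}{(R+u)^2},\qquad x=e^{-u+i\theta}$$
on each punctured disk. Fix such an $R\ge10$ and put
$$M:=\Sigma\setminus\bigcup_e\{|x_e|<1\},\qquad M^+:=\Sigma\setminus\bigcup_e\{|x_e|<\tfrac12\}.$$

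**2.2.** The integrable holomorphic quadratic differentials on $X_0$ form a space of dimension $m:=d-k$. Choose smooth Beltrami differentials $\mu_1,\dots,\mu_m$ which represent a basis of its dual and vanish on the disks $|x_e|\le2$. This is possible by the identity theorem. Write $h_0=\sigma^2|dz|^2$ locally, and for small $w\in\mathbb C^m$ put
$$h_w:=\sigma^2\Bigl|dz+\sum_aw_a\mu_a\,d\bar z\Bigr|^2.$$
Then $w$ is a holomorphic local coordinate on the Teichmüller space of $X_0$.

Let $b=(t,w)$ lie in a small polydisk $B\subset\mathbb C^k\times\mathbb C^m$. Give $M$ the conformal structure of $h_w$ and restore the disks at the marked points. For the $j$th nodal pair $\{e,e'\}$ attach the **neck**
$$N_j:=\{(x,y)\in\mathbb D^2:xy=t_j\}$$
by $x=x_e$ and $y=x_{e'}$. The resulting curves $Q_b$ contain $M^+$ and form the **plumbing family** $Q\to B$.

This family is a universal unfolding of $C$ [21]. The classifying maps $B\to\bar{\mathcal M}_{g,n}$ and $Q\to\bar{\mathcal M}_{g,n+1}$ to the projective coarse moduli spaces are holomorphic [1]. We write $B^*$ for the set where no $t_j$ vanishes. The Poincaré metric of $Q_b$ is that of the complement of its nodes and marked points.

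**Definition 2.3.** Put $s(t):=1/\log(1/|t|)$ and $s(0):=0$. A parameter
$$\lambda=(s,t,w)\in\mathbb R^k\times\mathbb C^k\times\mathbb C^m$$
is **geometric** if $s_j=s(t_j)$ for all $j$. A function on $B$ or $B^*$ is **$s$-analytic** if, near the origin, it is the restriction to geometric parameters of an analytic function defined near $\lambda=0$. Functions near a point of $C\subset Q$ are treated in the same way, using analytic functions on open subsets of $\mathbb R^k\times Q$.

**Remark 2.4.** This notion depends only on the universal unfolding. Any other defining function of the divisor $t_j=0$ has the form $t_j'=t_je^f$ with $f$ holomorphic, and then $s_j'=s_j/(1-s_j\operatorname{Re}f)$.

## 3 Convergent expansions

In this section we state the two theorems on which the paper rests and draw their first consequences. Both are proved in Section 9.

**Theorem 3.1 (Poincaré metric).** *After shrinking $B$ the following holds.*

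**(i)** *Let $z$ be a holomorphic fiber coordinate on $Q$ near a point of $C$ which is neither a node nor a marked point. Then the Poincaré metric of $Q_b$ is $e^{2f}|dz|^2$ with $f$ $s$-analytic.*

**(ii)** *For the $j$th node there are an analytic real function $c(\lambda)$ and an analytic function $\zeta(\lambda,x,y)$, holomorphic in $|x|,|y|<1$, such that for geometric $\lambda$ the Poincaré metric on $N_j\cap\{x\neq0\}$ is*
$$\frac{|dZ|^2}{S(\kappa,\operatorname{Re}Z)^2},\qquad Z:=-\log x+\zeta,\qquad \kappa:=\frac{\pi s_j}{1+s_jc}.$$
*If $t_j\ne0$, the closed geodesic around the neck has length $2\pi\kappa$.*

**(iii)** *Near a marked point the same formula holds with $\kappa=0$ and $\zeta=\zeta(\lambda,x)$.*

**3.2.** We recall the coordinates of Fenchel and Nielsen [5, 10]. A hyperbolic pair of pants with numbered ends is determined by three lengths, where length zero means a cusp. Any two ends are joined by a unique **seam**, i.e. a simple geodesic arc which meets boundary geodesics orthogonally or runs out into cusps. The seams cut the pair of pants into two **hexagons**, in which a side of length zero is an ideal vertex. The **base point** of a boundary geodesic is the foot of the seam leading to the cyclically next end.

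A **pattern** $G$ is a rule for assembling $2g-2+n$ pairs of pants, along $d$ **cuffs**, into a surface of type $(g,n)$. Suppose the $j$th cuff has length $\ell_j$ and receives base points $q,q'$ from its two sides. Orient it as the boundary of the side of $q$. The **twist angle** $\vartheta_j$ is $2\pi/\ell_j$ times the distance from $q'$ to $q$. Gluing defines a map
$$\Phi_G:(0,\infty)^d\times\mathbb R^d\to\mathcal M_{g,n}.$$
The functions $(\ell,\vartheta)$ are global analytic coordinates on Teichmüller space $\mathcal T$, and $\Phi_G$ is the projection to moduli space. A **Siegel set** is a set
$$\mathfrak S=\{0<\ell_j\le L,\ |\vartheta_j|\le L\ \text{ for all }j\}.$$
There are finitely many patterns. By Bers' theorem [4], their Siegel sets cover $\mathcal M_{g,n}$ when $L$ is large.

If $\ell_1=\dots=\ell_k=0$ and the other lengths are positive, the same construction gives a stable curve $C$ with $k$ nodes. Every stable curve arises in this way. For $b\in B^*$ the curve $Q_b$ inherits a decomposition with pattern $G$.

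**Theorem 3.3 (Fenchel–Nielsen coordinates).** *In this situation the functions*
$$\ell_j\quad(1\le j\le d),\qquad \vartheta_j-\arg t_j\quad(j\le k),\qquad \vartheta_j\quad(j>k)$$
*on $B^*$ are $s$-analytic, the angles being taken modulo $2\pi$. At $s=t=0$, the series for $(\ell_j,\vartheta_j)_{j>k}$ give the Fenchel–Nielsen coordinates of the Riemann surface $(X_0,h_w)$.*

**Corollary 3.4 (Weil–Petersson metric).** *The coefficients of the Weil–Petersson metric in the frame $t_j\partial/\partial t_j$, $\partial/\partial w_a$ are $s$-analytic.*

*Proof.* Wolpert's formula [25] says that the Kähler form is a constant multiple of $\sum_jd\ell_j\wedge d\tau_j$, where $\tau_j=\ell_j\vartheta_j/2\pi$. Hence it is a constant multiple of $\sum_j\ell_j\,d\ell_j\wedge d\vartheta_j$.

The vector field $t_j\partial/\partial t_j$ acts on power series in $\lambda$ as $t_j\partial_{t_j}+\frac12s_j^2\partial_{s_j}$, and it sends $\arg t_j$ to a constant. So the members of the frame and their conjugates send each $\ell_j$ and each $\vartheta_j$ to an $s$-analytic function. ∎

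**Corollary 3.5.** *Write $t_j=e^{-1/s_j+i\theta_j}$. The functions in 3.1(i), 3.3 and 3.4 are $C^\infty$ in $(s,\theta,w)$ up to all the faces $s_j=0$. Their Taylor series in $s$ at $s=0$ are independent of $\theta$ and converge. The sum of each series differs from the function by $O(\max_j|t_j|)$.*

*Proof.* The function $t_j$ is smooth in $(s_j,\theta_j)$ and vanishes to infinite order at $s_j=0$. Hence for analytic $f(s,t,w)$ the Taylor series in question is that of $f(s,0,w)$. ∎

**Remark 3.6.** There are no logarithmic terms inside the neck either. Put $u=-\log|x|$, $U=\operatorname{Re}Z$ and $s=s_j$. The ratio of the Poincaré line element to the model $|dx/x|/S(\pi s,u)$ is
$$\Bigl|x\frac{dZ}{dx}\Bigr|\cdot\frac uU\cdot\frac{\sin(\pi su)/(\pi su)}{\sin(\kappa U)/(\kappa U)}.$$
In the region $u\ge1$, $su\le\frac23$, the functions $s$, $x$, $y$, $U/u$ and $\kappa U$ are smooth in $1/u$, $su$, the angles and the remaining parameters. Hence so is the ratio. The other end of the neck is symmetric.

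## 4 Definability

In this section we deduce the first half of Theorem C from Theorem 3.3.

**4.1.** The **definable** sets form the smallest family of subsets of the spaces $\mathbb R^q$ which is closed under Boolean operations, products and linear images, and which contains the algebraic sets, the graph of $\exp$, and the graphs of analytic functions restricted to compact boxes. A map is definable if its graph is. This structure is denoted $\mathbb R_{\rm an,exp}$. It is o-minimal [7]: every definable subset of $\mathbb R$ is a finite union of points and intervals. We regard a quasiprojective variety as a semialgebraic set.

**Theorem 4.2 (Moduli).** *The restriction of $\Phi_G$ to a Siegel set is definable.*

*Proof.* The closure of $\mathfrak S$ in $[0,\infty)^d\times\mathbb R^d$ is compact. So it suffices to show that each point $z^0=(\ell^0,\vartheta^0)$ of this closure has a neighborhood such that $\Phi_G$ is definable on the part where all $\ell_j>0$.

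Number the cuffs so that $\ell_j^0=0$ exactly for $j\le k$, and let $C$ be the corresponding stable curve. Put $t_j:=e^{-1/s_j+i\theta_j}$ for $s_j>0$ and $t_j:=0$ for $s_j\le0$. Substitution in the series of Theorem 3.3 gives a $C^\infty$ map
$$\Psi(s,\theta,w):=(\ell,\vartheta).$$
For $j\le k$ it has the form
$$\ell_j=\frac{2\pi^2s_j}{1+s_jc_j(\lambda)},\qquad\vartheta_j=\theta_j+v_j(\lambda),$$
with $c_j$ and $v_j$ analytic. Choose $\theta^0$, and the branches of the remaining angles, so that $\Psi(0,\theta^0,0)=z^0$. The map $\Psi$ is definable on a small box about $(0,\theta^0,0)$.

Order the target coordinates as $(\ell_j)_{j\le k}$, $(\vartheta_j)_{j\le k}$, $(\ell_j,\vartheta_j)_{j>k}$. The Jacobian at the center is
$$\begin{pmatrix}2\pi^2I&0&0\\ *&I&*\\ *&0&J\end{pmatrix}.$$
Here $J$ is the Jacobian of the Fenchel–Nielsen coordinates on the Teichmüller space of $X_0$, so it is invertible. Thus $\Psi$ maps a small box diffeomorphically onto a neighborhood of $z^0$.

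For $j\le k$ the signs of $\ell_j$ and $s_j$ agree. Where all $s_j>0$, the point $\Phi_G(\Psi(s,\theta,w))$ is the image of $(t,w)$ under the classifying map. That map is holomorphic on $B$, hence definable on a smaller polydisk. Therefore $\Phi_G=(\Phi_G\circ\Psi)\circ\Psi^{-1}$ is definable on the required set. ∎

Now fix one hexagon of the pattern $G$. Hyperbolic trigonometry provides oriented isometric copies $D_\ell\subset\mathbb H$ of this hexagon which, together with their sides, depend definably on $\ell$. A point of $D_\ell$ determines a point of the surface $\Phi_G(\ell,\vartheta)$, and hence a point of $\mathcal M_{g,n+1}$.

**Theorem 4.3 (Uniformizing maps).** *The resulting map*
$$\{(\ell,\vartheta,z):(\ell,\vartheta)\in\mathfrak S,\ z\in D_\ell\}\to\mathcal M_{g,n+1}$$
*is definable.*

*Proof.* This is postponed to Section 9. ∎

**Corollary 4.4.** *The systole is a definable function on $\mathcal M_{g,n}$. As $\varepsilon$ ranges over the positive reals and $V$ over the subvarieties of $\mathcal M_{g,n}$ of bounded degree, the sets $\{X\in V:\operatorname{sys}(X)\ge\varepsilon\}$ have only finitely many homeomorphism types.*

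*Proof.* Near a smooth curve the systole is the minimum of finitely many analytic functions on $B$. Near a curve with nodes, every primitive closed geodesic other than those around the necks meets $M$. Its length is then bounded below, by Theorem 3.1(i). So there the systole equals $\min_{j\le k}\ell_j$, which is definable.

Since $\bar{\mathcal M}_{g,n}$ is compact, the first assertion follows. The second holds because a definable family has finitely many homeomorphism types [6, Chapter 9]. ∎

## 5 Algebraic points

In this section we deduce Theorem D from Theorem 4.2.

**5.1.** We need four known facts.

**(a)** An irreducible representation of a finitely generated group in $\mathrm{PSL}_2(\mathbb C)$ is determined up to conjugacy by its squared traces [9]. By the Hilbert basis theorem, finitely many group elements $\gamma_1,\dots,\gamma_r$ suffice. We fix such elements in the surface group.

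**(b)** The space $\mathcal T$ is biholomorphic to a bounded domain. Let $\mathcal T^c$ be its complex conjugate. Simultaneous uniformization maps $\mathcal T\times\mathcal T^c$ holomorphically and injectively to conjugacy classes of quasi-Fuchsian representations, and gives the Fuchsian representations on the diagonal [3, 10]. So the squared traces of the $\gamma_a$ define an injective holomorphic map
$$T:\mathcal T\times\mathcal T^c\to\mathbb C^r.$$
We put $\operatorname{tr}(z):=T(z,z)$.

**(c)** The projection $\mathcal T\to\mathcal M_{g,n}$ factors as a covering map $\mathcal T\to\mathcal M'$ onto a smooth quasiprojective variety, followed by a finite morphism [1].

**(d)** Suppose that a definable set $Y\subset\mathbb R^q$ contains no semialgebraic arc. Then the number of its algebraic points of degree at most $\delta$ and multiplicative height at most $H$ is $O(H^\varepsilon)$, for all $\delta$ and all $\varepsilon>0$ [19, 20].

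**Theorem 5.2.** *Fix a projective embedding of $\mathcal M_{g,n}$ over $\bar{\mathbb Q}$, a Siegel set $\mathfrak S$, and numbers $\delta,\varepsilon>0$. The number of $z\in\mathfrak S$ for which both $\operatorname{tr}(z)$ and $\Phi_G(z)$ are algebraic, of degree at most $\delta$ and height at most $H$, is $O(H^\varepsilon)$.*

*Proof.* Each element of the Fuchsian group is a product of isometries matching sides of the model hexagons and of translations along the cuffs. These depend definably on $(\ell,\vartheta)$. So $\operatorname{tr}$ is definable, and by Theorem 4.2 so is
$$Y:=\{(\operatorname{tr}(z),\Phi_G(z)):z\in\mathfrak S\}.$$
The map $\mathfrak S\to Y$ is bijective. Passing to real and imaginary parts in affine charts changes degrees and heights at most polynomially. By (d) it remains to show that $Y$ contains no semialgebraic arc.

Suppose that $\rho\mapsto(\operatorname{tr}(z(\rho)),\Phi_G(z(\rho)))$ is injective and semialgebraic on an interval. The path $z(\rho)$ is definable, so it is continuous on a smaller interval. Its image $z'(\rho)$ in $\mathcal M'$ is a continuous lift of a semialgebraic path through a finite morphism. After shrinking the interval again, the affine coordinates of $z'(\rho)$, their complex conjugates, and $\operatorname{tr}(z(\rho))$ are all analytic and algebraic in $\rho$.

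Hence the interval lies in a smooth connected affine complex curve $\Gamma$ on which all these functions are regular. They give holomorphic maps from $\Gamma$ to $\mathcal M'$, to its conjugate, and to $\mathbb C^r$. Call the last map $f$. Lift the first two to a map
$$(z_1,z_2):\tilde\Gamma\to\mathcal T\times\mathcal T^c$$
on the universal cover, equal to $(z(\rho),z(\rho))$ along a lift of the interval.

The identity theorem gives $T(z_1,z_2)=f$ on $\tilde\Gamma$. Since $T$ is injective and $f$ is defined on $\Gamma$, the map $z_1$ descends to $\Gamma$. A bounded holomorphic function on an affine curve is constant. So $z(\rho)$ is constant, a contradiction. ∎

## 6 The local model

In this section we write down a family of hyperbolic metrics near the special points and compute their Cauchy data. The parameters $s$ and $t$ are independent.

**6.1.** Let $\mathcal H$ be the real Hilbert space of power series
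$$A(x)=\sum_{\nu\ge0}a_\nu x^\nu,\qquad a_0\in\mathbb R,\qquad \|A\|^2:=\sum_\nu(1+\nu)^9|a_\nu|^2<\infty.$$
This is a Hardy space with boundary values in $H^{9/2}(S^1)$. Its elements are of class $C^3$ on $\mathbb D$.

Let $A=(A_e)$ assign an element of $\mathcal H$ to each special point. If $\{e,e'\}$ is the $j$th nodal pair, define
$$Z_e(x):=R-\log x+A_e(x)-A_{e'}(t_j/x)+A_{e'}(0)$$
for $|t_j|\le|x|\le1$, $x\ne0$, and
$$\kappa_e:=\frac{\pi s_j}{1+s_j\bigl(2R+A_e(0)+A_{e'}(0)\bigr)}.$$
If $e$ is a marked point, define $Z_e(x):=R-\log x+A_e(x)$ and $\kappa_e:=0$.

Write $Z_e=U_e+iV_e$. The function $V_e$ is defined modulo $2\pi$, while $U_e$ and $dZ_e$ are single valued. For small $A$ we have
$$|Z_e-R+\log x|\le\tfrac12,\qquad|xZ_e'+1|\le\tfrac12\tag{1}$$
on the whole domain, uniformly in $t$. The **model metric** is
$$h^e:=\frac{|dZ_e|^2}{S(\kappa_e,U_e)^2}.$$

**Lemma 6.2.** *Let $(s,t,A)$ be small.*

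**(i)** *The tensor $h^e$ is a hyperbolic metric on $\frac12\le|x|\le1$, of class $C^2$ up to the boundary, with developing map $E_{\kappa_e}\circ Z_e$.*

**(ii)** *If $t_j\ne0$ and $s_j=s(t_j)$, then $h^e$ and $h^{e'}$ are the same hyperbolic metric on the whole neck $N_j$. The set $U_e=\pi/2\kappa_e$ is a closed geodesic of length $2\pi\kappa_e$, with arc length element $\kappa_e|dV_e|$.*

**(iii)** *If $s_j=t_j=0$, or if $e$ is a marked point, then $h^e$ is a hyperbolic metric on $0<|x|\le1$ which is complete at the puncture.*

*Proof.* For real $\kappa$ and $Z=U+iV$ we have
$$\operatorname{Im}E_\kappa=e^{-\kappa V}S(\kappa,U),\qquad|dE_\kappa|=e^{-\kappa V}|dZ|.$$
So $h^e$ is the pullback of the metric of $\mathbb H$ wherever $S(\kappa_e,U_e)>0$. By (1) the form $dZ_e$ has no zeros and $U_e>0$. On the annulus in (i) the product $\kappa_eU_e$ is small, and (i) follows. In case (iii) we have $\kappa_e=0$, and (1) shows that $h^e$ is comparable to $h_0$.

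For $xy=t_j\neq0$ the nonconstant terms cancel in the sum
$$Z_e(x)+Z_{e'}(y)\equiv2R+A_e(0)+A_{e'}(0)-\log t_j\pmod{2\pi i}.\tag{2}$$
If $s_j=s(t_j)$, the real part of (2) reads $U_e+U_{e'}=\pi/\kappa$, where $\kappa:=\kappa_e=\kappa_{e'}$. Both summands are positive. Hence $0<\kappa U_e<\pi$ and $\sin\kappa U_e=\sin\kappa U_{e'}$. Since $dZ_e=-dZ_{e'}$, the two metrics agree on $N_j$.

By (1) we have $\partial_uU_e\ge\frac12$. So the set $U_e=\pi/2\kappa$ is a single closed curve going once around the neck. It develops into the vertical line through $-1/\kappa$. Along it $S=1/\kappa$, and $V_e$ changes monotonically by $2\pi$. This proves (ii). ∎

**Remark 6.3.** By (2), the functions $\xi=e^{-Z_e}$ and $\eta=e^{-Z_{e'}}$ have constant product on $xy=t_j$. These are the pairs which make up the local model of Robbin and Salamon [21], here parametrized by their logarithms.

**6.4.** Write $h^e=e^{2\psi_e}h_0$. The restrictions of the functions $\psi_e$ and $\partial_u\psi_e$ to the circles $|x_e|=1$ are the **Cauchy data** of the model. They lie in the space
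$$\mathcal W:=H^{7/2}(\partial M,\mathbb R)\oplus H^{5/2}(\partial M,\mathbb R).$$
Let $\mathcal U_{s,t}\subset\mathcal W$ be the set of Cauchy data obtained from small $A$. Let $\Lambda$ be the operator which, on each circle, multiplies $e^{\pm i\nu\theta}$ by
$$\Lambda_\nu:=\nu+\frac1{R(1+\nu R)}>0,\qquad\nu\ge0.$$

**Theorem 6.5 (Local model).** *Near the origin, $\mathcal U_{s,t}$ is the graph of a map $f\mapsto\mathcal L(s,t,f)$ from $H^{7/2}$ to $H^{5/2}$. Both $\mathcal L$ and the parameter $A$ are analytic functions of $(s,t,f)$ which vanish at the origin, and*
$$\partial_f\mathcal L(0,0,0)=-\Lambda.$$

*Proof.* **Step 1.** *The Cauchy data are analytic in $(s,t,A)$.*

The series $A(t/x)=\sum a_\nu t^\nu x^{-\nu}$ defines a holomorphic map from $\{|t|<1\}$ to the bounded real linear operators $\mathcal H\to H^{9/2}(S^1,\mathbb C)$. The function $\kappa_e$ is analytic by its definition. Dropping the index $e$, on the unit circle we have
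$$\psi=\log|xZ'|+\log R-\log S(\kappa,U),$$
$$\partial_u\psi=-\operatorname{Re}\frac{x(xZ')'}{xZ'}+\frac1R+\frac{\cos\kappa U}{S(\kappa,U)}\operatorname{Re}(xZ').$$
Here $U$, $xZ'$ and $x(xZ')'$ are analytic with values in $H^{9/2}$, $H^{7/2}$ and $H^{5/2}$. They are close to the constants $R$, $-1$ and $0$. These Sobolev spaces are Banach algebras, so substitution in convergent power series proves Step 1.

**Step 2.** *We compute the derivative in $A$ at the origin.*

For $s=t=0$ we have
$$\psi=\log|1-xA'|-\log\Bigl(1+\frac{\operatorname{Re}A}{R+u}\Bigr).$$
The derivative at $A=0$ in the direction $ax^\nu$ is
$$\hat\psi=-\Bigl(\nu+\frac1{R+u}\Bigr)\operatorname{Re}(ax^\nu).$$
Thus the linearized Dirichlet data define an isomorphism $\mathcal H\to H^{7/2}(S^1,\mathbb R)$. At $u=0$,
$$\partial_u\hat\psi=\Bigl(\nu^2+\frac\nu R+\frac1{R^2}\Bigr)\operatorname{Re}(ax^\nu)=-\Lambda_\nu\hat\psi.$$
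The analytic implicit function theorem now expresses $A$ in terms of $(s,t)$ and $f=\psi|_{\partial M}$. The theorem follows. ∎

## 7 Hardy decompositions

In this section we match the model metrics with a hyperbolic metric on $M$.

**7.1.** Let $\Delta_w=\operatorname{div}\operatorname{grad}$ and $K_w$ be the Laplacian and the curvature of $h_w$. The metric $e^{2\phi}h_w$ is hyperbolic exactly when
$$\Delta_w\phi-e^{2\phi}-K_w=0.\tag{3}$$
Let $\mathcal V_w\subset\mathcal W$ be the set of Cauchy data $(\phi,\partial_u\phi)|_{\partial M}$ of small solutions $\phi\in H^4(M)$. Note that $\partial_u$ points out of $M$. Define the operator $N$ by $Nf:=\partial_u\hat\phi|_{\partial M}$, where
$$\Delta_0\hat\phi=2\hat\phi,\qquad\hat\phi|_{\partial M}=f.$$

**Lemma 7.2.** *Near the origin, $\mathcal V_w$ is the graph of a map $f\mapsto\mathcal N(w,f)$. Both $\mathcal N$ and the solution $\phi$ are analytic functions of $(w,f)$ which vanish at the origin, and $\partial_f\mathcal N(0,0)=N$.*

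*Proof.* The coefficients of (3) are analytic in $w$, and $H^4(M)$ is a Banach algebra. So the left side of (3), together with $\phi|_{\partial M}$, is an analytic function of $(w,\phi)$ with values in $H^2(M)\oplus H^{7/2}(\partial M)$. It vanishes at the origin because $K_0=-1$. Its derivative in $\phi$ there is the Dirichlet problem for $\Delta_0-2$, which is an isomorphism. Apply the implicit function theorem. ∎

**Lemma 7.3 (Transversality).** *The operator $N+\Lambda:H^{7/2}\to H^{5/2}$ is invertible. Equivalently,*
$$\mathcal W=T_0\,\mathcal U_{0,0}\oplus T_0\mathcal V_0.$$

*Proof.* The Dirichlet-to-Neumann operator of $\Delta_0-2$ is pseudodifferential of order one, and its principal symbol is the length of the covector [22, Chapter 7]. The vectors $\partial_u$ and $\partial_\theta$ have equal length. So $N+\Lambda$ differs from the invertible Fourier multiplier $2|\nu|+1$ by an operator of order zero. Hence it is Fredholm of index zero. Green's formula gives
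$$\int_{\partial M}f\,Nf\,d\theta=\int_M\bigl(|\nabla\hat\phi|^2+2\hat\phi^2\bigr)\ge0,$$
with $d\theta$ the positive angular measure. Since $\Lambda$ is positive definite, the kernel is zero. ∎

**Theorem 7.4.** *There are analytic maps $\lambda\mapsto\phi_\lambda\in H^4(M)$ and $\lambda\mapsto A_\lambda$, vanishing at $\lambda=0$, with the following properties.*

**(i)** *For every small $\lambda$, the metric $e^{2\phi_\lambda}h_w$ and the model metrics $h^e$ fit together to a hyperbolic metric $\hat h_\lambda$ on $M^+$, smooth in the interior.*

**(ii)** *For geometric $\lambda$ they fit together to the Poincaré metric of $Q_b$.*

*Proof.* The manifolds $\mathcal U_{s,t}$ and $\mathcal V_w$ meet where
$$\mathcal N(w,f)-\mathcal L(s,t,f)=0.$$
This equation is analytic. Its derivative in $f$ at the origin is the invertible operator $N+\Lambda$. So it has an analytic solution $f(\lambda)$ with $f(0)=0$, and this solution determines $\phi_\lambda$ and $A_\lambda$.

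The functions $\phi_\lambda$ and $\psi_e$ are of class $C^2$ up to $\partial M$ and have the same Cauchy data. Together they form a $C^1$ weak solution of (3), which is smooth by elliptic regularity. This proves (i).

For geometric $\lambda$, Lemma 6.2 extends $\hat h_\lambda$ to a complete conformal hyperbolic metric on $Q_b$ minus its nodes and marked points. There is only one such metric. This proves (ii). ∎

## 8 Developing maps

In this section we show that the developing maps of $\hat h_\lambda$ are analytic in $\lambda$. Let $\tilde M$ be the universal cover of a component of $M^+$. A **lifted annulus** is a component of the preimage of an annulus $\frac12\le|x_e|\le1$, together with a branch of $\log x_e$ on it.

**Lemma 8.1.** *There are orientation preserving local isometries $F_\lambda:(\tilde M,\hat h_\lambda)\to\mathbb H$ with the following properties.*

**(i)** *The map $\lambda\mapsto F_\lambda|_K\in C^0(K)$ is analytic for each compact $K$. The holonomy of each deck transformation is analytic in $\lambda$.*

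**(ii)** *On each lifted annulus,*
$$F_\lambda=\gamma(\lambda)\circ E_{\kappa_e}\circ Z_e\tag{4}$$
*with $\gamma(\lambda)\in\mathrm{PSL}_2(\mathbb R)$ analytic in $\lambda$.*

**(iii)** *In a holomorphic fiber coordinate $z$ on $Q$ at an interior point of $M^+$, the map $F$ is jointly analytic in $(\lambda,z)$.*

*Proof.* Identify $\mathrm{PSL}_2(\mathbb R)$ with the oriented orthonormal frame bundle of $\mathbb H$. Fix a smooth oriented frame field on $\tilde M$ and orthonormalize it with respect to $\hat h_\lambda$. Let $P_\lambda(p)\in\mathrm{PSL}_2(\mathbb R)$ be the image of the frame at $p$ under a developing map. Normalize the developing map by $P_\lambda(p_0)=1$, where $p_0$ lies over $M$.

The structure equations give $P_\lambda^{-1}dP_\lambda=\Omega_\lambda$, where the components of $\Omega_\lambda$ are the coframe and its connection form. Since $H^4(M)\subset C^2(M)$, the form $\Omega_\lambda$ is analytic in $\lambda$ in the $C^0$ norm on compact sets over $M$. Solving this linear equation by iterated integrals, along paths of bounded length, shows that the same is true of $P_\lambda$. Thus the 1-jet of $F_\lambda$ over $M$ is analytic in $\lambda$.

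An isometry of $\mathbb H$ is determined by its effect on one frame. This proves the assertion about holonomy. It also proves (ii): by Lemma 6.2(i) an identity (4) holds for some $\gamma(\lambda)$, and we compare 1-jets at a point with $|x_e|=1$. Formula (4) then extends (i) over the annuli.

To prove (iii), choose a small closed disk $D$ about the given point. The slices $B\times\{p\}$ of $Q$ are holomorphic, so $b\mapsto z(b,\cdot)\in C^1(D)$ is holomorphic. The map $F_\lambda$ is holomorphic in $z$. Hence
$$F(\lambda,z)=\frac1{2\pi i}\oint_{\partial D}\frac{F_\lambda(p)\,d_pz(b,p)}{z(b,p)-z},$$
and the right side is jointly analytic by (i). ∎

## 9 Proofs of the main theorems

*Proof of Theorem 3.1.* Assertions (ii) and (iii) follow from Theorem 7.4 and Lemma 6.2. At a node we take
$$c=2R+A_e(0)+A_{e'}(0),\qquad\zeta=R+A_e(x)-A_{e'}(y)+A_{e'}(0),$$
with $A=A_\lambda$. At a marked point we take $\zeta=R+A_e(x)$. These functions are analytic, because evaluation $(A,x)\mapsto A(x)$ is analytic for $|x|<1$.

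Substituting $y=t_j/x$ gives (i) at the points of $C$ with $0<|x_e|<1$. Every other point in (i) is interior to $M^+$. There $e^f=|\partial_zF|/\operatorname{Im}F$, and Lemma 8.1(iii) applies. ∎

*Proof of Theorem 3.3.* By Remark 2.4 we may increase $R$. So we assume that the disks $|x_e|\le2$ miss the cuffs of $X_0$, and meet its seams only in the rays along which these run into cusps.

**Step 1.** *Each lifted end of a pair of pants of $X_0$ determines an analytic function $X(\lambda)\in\mathfrak{sl}_2(\mathbb R)$.*

If the end is a cuff, its stabilizer has a generator whose holonomy is hyperbolic for small $\lambda$. Let $X(\lambda)$ be the logarithm of this holonomy. It is analytic by Lemma 8.1(i), and so is the translation length $\ell_j$.

If the end is a cusp of $X_0$, it corresponds to a lifted annulus. The map $E_\kappa$ carries the vector field $\partial_V$ to $-(1+\kappa z)\partial_z$, which is a Killing field on $\mathbb H$. Let $X(\lambda)$ be the image of this field under the isometry $\gamma(\lambda)$ of (4).

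For geometric $\lambda$, the map $F_\lambda$ extends to an isometry from the universal cover of the complete hyperbolic surface onto $\mathbb H$. Formula (4) persists on the whole lifted neck or punctured disk. By Lemma 6.2, either $X(\lambda)$ is hyperbolic and its axis is the lifted boundary geodesic, or it is parabolic and fixes the lifted cusp. For $j\le k$ the length $\ell_j=2\pi\kappa_e$ is analytic too.

**Step 2.** *The endpoints of the geodesics carrying the lifted seams extend to analytic functions of $\lambda$.*

A lifted seam of $X_0$ joins two lifted ends, with elements $X$ and $X'$. For geometric $\lambda$ the corresponding seam of $Q_b$ lies in the same homotopy class of arcs. So it lifts to the common perpendicular of the axes of $X(\lambda)$ and $X'(\lambda)$. Here a geodesic is called perpendicular to a parabolic element if it ends at the fixed point.

The generator of translation along this perpendicular is orthogonal to $X$ and $X'$ for the Killing form. So is the nonzero element $[X,X']$. Hence $[X,X']$ is hyperbolic and the perpendicular is its axis. This holds in particular at $\lambda=0$. Therefore $[X,X']$ is hyperbolic for all small $\lambda$, and its two fixed points are analytic in $\lambda$.

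**Step 3.** *We compute the twist angles.*

Let $j>k$. The two base points on the $j$th cuff lift to the intersections of its axis with two geodesics from Step 2. These intersections are transverse at $\lambda=0$, so $\vartheta_j$ is analytic. The parameters $(0,0,w)$ are geometric, and this gives the last assertion of the theorem.

Let $j\le k$, with nodal pair $\{e,e'\}$. Take the lifted seam which defines the base point on the side of $e$, and apply $\gamma(\lambda)^{-1}$ to it. At $\lambda=0$ the result lies on a vertical line. Let $a(\lambda)\in\mathbb R$ be the endpoint which is finite at $\lambda=0$.

For geometric $\lambda$ with $t_j\ne0$, this geodesic is a semicircle centered at $-1/\kappa$, where $\kappa=\kappa_e$. It is therefore the image under $E_\kappa$ of the segment $V=v_e$ with $E_\kappa(iv_e)=a$. Thus
$$v_e=-\frac{\log(1+\kappa a)}{\kappa},$$
and this is analytic in $\lambda$, also where $\kappa=0$.

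The two base points are given by $V_e=v_e$ and $V_{e'}=v_{e'}$. The imaginary part of (2) reads $V_e+V_{e'}\equiv-\arg t_j$. The function $V_e$ increases in the boundary orientation of the side of $e$. Hence
$$\vartheta_j\equiv\arg t_j+v_e(\lambda)+v_{e'}(\lambda)\pmod{2\pi}.\qquad∎$$

*Proof of Theorem 4.3.* As in the proof of Theorem 4.2, it suffices to work over a small box in the variables $(s,\theta,w)$, with all $s_j>0$.

Let $D'_\lambda\subset\mathbb H$ be a lift of the given hexagon, bounded by the geodesics of Steps 1 and 2 above. It depends definably on $\lambda$. So does the unique isometry $D_\ell\to D'_\lambda$ which matches corresponding sides. The classifying map $Q\to\bar{\mathcal M}_{g,n+1}$ is holomorphic, hence definable over a smaller polydisk. It remains to show that the covering projections $D'_\lambda\to Q_b$ form a definable family.

Consider an end of the hexagon which is a cusp of $X_0$, and use $Z=U+iV$ as a coordinate on $\mathbb H$ by means of $\gamma\circ E_\kappa$. The hexagon lies between two seams $V=v$ and $V=v'$, where $v$ and $v'$ are bounded. So its part with $U\ge R+1$ lies in the rectangle
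$$R+1\le U\le\pi/2\kappa,\qquad v\le V\le v',$$
with no upper bound on $U$ at a marked point. By (1) and the contraction principle, every point of this rectangle is a value of $Z_e$ on a sector
$$|x|\le\tfrac34,\qquad|y|\le\tfrac34,\qquad|\arg x|\le c_0.\tag{5}$$
The constant $c_0$ is independent of $\lambda$, and the condition on $y$ is omitted at a marked point.

The rest of $D'_\lambda$ is bounded by compact arcs of seams, of cuffs, and of the curves $U=R+1$. These arcs converge as $\lambda\to0$. Enlarging $c_0$, we conclude that for small $\lambda$ the whole hexagon is covered by the images of a fixed compact subset of the interior of $\tilde M$ and of at most three sectors (5).

Cover this compact set by finitely many closed coordinate disks. On each of them $F$ is definable, by Lemma 8.1(iii). On a sector the function $\log x$ is definable, and $Z_e+\log x$ is a restricted analytic function. Moreover
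$$e^{i\kappa Z}=e^{-\kappa V}(\cos\kappa U+i\sin\kappa U),\qquad0\le\kappa U\le\pi,$$
so sine and cosine are needed only on a compact interval. By (4), the map $F$ is definable on the sector.

The graph of the covering projection consists of the pairs $(F_\lambda(p),[p])$, where $p$ lies in one of these finitely many pieces, $[p]$ is its image in $Q_b$, and $F_\lambda(p)\in D'_\lambda$. This set is definable. ∎

**Remark 9.1.** The use of a logarithmic quantity as an independent variable in the implicit function theorem also occurs in Traizet's work on opening nodes [23]. What makes it effective here is identity (2): the length of the neck enters the matching problem only through the single number $\kappa$.
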